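\documentclass[a4paper,11pt]{amsart}

\usepackage{mathpazo}
\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\def\args{\;\cdot\;}

\title[Exotic semi-norms in all degrees]%
      {Exotic finite functorial semi-norms\\ in all degrees and on simply connected spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that in each degree at least~$2$ no finite functorial
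  semi-norm on singular homology carries all the others; in
  particular, the $\ell^1$-semi-norm does not. We also answer a
  question of Gromov: in positive degree~$d$, some finite functorial
  semi-norm is non-trivial on a simply connected space if and only
  if~$d \geq 8$. Finally, we construct a strongly inflexible aspherical
  $4$-manifold whose simplicial volume is zero.
\end{abstract}

\maketitle

\section{Introduction}

A finite functorial semi-norm on singular homology bounds the degrees
of maps to every manifold whose fundamental class it detects. The
$\ell^1$-semi-norm detects hyperbolic manifolds, but it vanishes on
fundamental classes of circle bundles and, in positive degrees, on
simply connected spaces (the definitions are given in
Section~\ref{sec:fsn}). To ask what other semi-norms can detect,
Fauser and L\"oh~\cite{FL} compare semi-norms by their zero sets:

\begin{defi}[carrying, universality~\cite{FL,LW}]
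  A functorial semi-norm $|\cdot|$ on~$H_d(\args;\R)$ \emph{carries}
  another one if the latter vanishes wherever $|\cdot|$ does. A finite
  functorial semi-norm is \emph{universal} if it carries every finite
  functorial semi-norm on~$H_d(\args;\R)$.
\end{defi}

The $\ell^1$-semi-norm is universal in degrees $0$
and~$1$~\cite[Section~2.1]{LW}. Fauser and L\"oh proved that it is not
universal for $d=3$ and for~$d\geq 5$. They left the degrees $2$
and~$4$ open and asked whether a universal semi-norm exists at
all~\cite[Theorem~1.2, Question~4.2]{FL}. L\"oh and Witzig showed that
one does exist if only finite CW-complexes are considered, and asked
again about the category of all
spaces~\cite[Corollary~1.2, Question~1.4]{LW}. We settle both the
missing degrees and this question:

\begin{thm}\label{thm:universal}
  Let $d \in \N_{\geq 2}$. Then there is no universal finite functorial
  semi-norm on~$H_d(\args;\R)$. In particular, there is a finite
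  functorial semi-norm on~$H_d(\args;\R)$ that is \emph{not} carried by
  the $\ell^1$-semi-norm.
\end{thm}

Gromov asked whether functorial semi-norms in positive degree must be
trivial on simply connected spaces~\cite[Remark~(b) in~5.35]{GrMS}.
Crowley and L\"oh gave counterexamples among semi-norms that may take
the value~$\infty$. For finite semi-norms they gave a positive answer
in degrees at most~$6$ and reduced the problem to the existence of
simply connected strongly inflexible manifolds~\cite[Section~1]{CL}.
Costoya, Mu\~noz, and Viruel conjectured that there are no such
manifolds~\cite[Section~1]{CMV}. We disprove this conjecture and
answer Gromov's question in every degree:

\begin{thm}\label{thm:sc}
  For $d \in \N_{>0}$ the following are equivalent:
  \begin{enumerate}
  \item We have $d \geq 8$.
  \item There is a strongly inflexible simply connected closed
    $d$-manifold.
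  \item Some finite functorial semi-norm on~$H_d(\args;\R)$ is non-zero
    on a homology class of a simply connected space.
  \end{enumerate}
\end{thm}

For comparison, the smallest simply connected manifolds of Crowley and
L\"oh that are merely inflexible have dimension~$64$. The proof of
Theorem~\ref{thm:sc} rests on a criterion for strong inflexibility in
terms of Sullivan algebras (Theorem~\ref{thm:criterion}). This
criterion is incompatible with a published result~\cite[Theorem~B]{CMV};
Remark~\ref{rem:cmv} locates the discrepancy by an explicit
computation. The criterion also supplies the dimension that is missing
from the second theorem of Fauser and L\"oh~\cite[Theorem~1.3]{FL}:

\begin{thm}\label{thm:aspherical}
  A strongly inflexible aspherical oriented closed connected
  $d$-manifold~$M$ with~$\|M\|=0$ exists if and only if~$d \geq 3$.
\end{thm}

Thus, in all degrees~$d\geq 3$, the $\ell^1$-semi-norm already fails to
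be universal on closed manifolds. Our examples in degree~$2$ are
infinite complexes, and we do not know whether finite ones exist
(Question~\ref{q:finite}).

\subsection*{Organisation of this article}

Section~\ref{sec:fsn} fixes the terminology and introduces tame
cohomology classes. Section~\ref{sec:sinflex} contains the criterion,
the constructions of manifolds, and the proof of
Theorem~\ref{thm:aspherical}. Theorems~\ref{thm:sc}
and~\ref{thm:universal} are proved in Section~\ref{sec:exotic}.

\section{Functorial semi-norms}\label{sec:fsn}

After fixing conventions, we describe how cohomology classes give rise
to functorial semi-norms.

\subsection{Terminology}

Manifolds are oriented, closed, connected, and smooth. A
\emph{functorial semi-norm} on~$H_d(\args;\R)$ assigns to each
space~$X$ a semi-norm $H_d(X;\R) \to [0,\infty]$ such that $|f_*\alpha|
\leq |\alpha|$ for all continuous maps~$f$. It is \emph{finite} if it
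omits the value~$\infty$. The \emph{$\ell^1$-semi-norm}
$\|\alpha\|_1$ is the infimum of~$\sum_j |a_j|$ over all singular
cycles $\sum_j a_j\sigma_j$ representing~$\alpha$, and $\|M\| :=
\|[M]\|_1$ is the \emph{simplicial volume} of a manifold~$M$. A
cohomology class is \emph{bounded} if it has a bounded representing
cocycle.

We will use three results of Gromov~\cite{GrVBC}: real cohomology
classes of degree at least~$2$ of hyperbolic manifolds are bounded;
total spaces of circle bundles over manifolds have simplicial
volume~$0$; and surfaces satisfy $\|\Sigma\| = 2\chi^-(\Sigma)$, where
$\chi^-(\Sigma) := \max(0,-\chi(\Sigma))$.

\begin{defi}[inflexibility~\cite{CL}]
  A $d$-manifold~$M$ is \emph{inflexible} if its self-maps have only
  finitely many degrees, and \emph{strongly inflexible} if for each
  $d$-manifold~$N$ the maps $N \to M$ have only finitely many degrees.
\end{defi}

By Thom's theorem~\cite{Thom}, each class in~$H_d(X;\R)$ is a linear
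combination of push-forwards of fundamental classes of manifolds. For
a rational class of a path-connected space a single manifold suffices.
If $X$ is simply connected and $d\geq 4$, the manifolds can be chosen
simply connected~\cite[Corollary~3.2]{CL}. In particular, admitting
topological manifolds~$N$ would not change the notion of strong
inflexibility.

\subsection{Tame cohomology classes}

The following is a variant of the domination semi-norms of Crowley and
L\"oh~\cite[Section~7.1]{CL}.

\begin{defi}[tame class]
  Let $c \in H^d(X;\R)$. For a space~$K$ and $\beta \in H_d(K;\R)$ we set
  \[ |\beta|_c := \sup \bigl\{ |\langle f^*c,\beta\rangle| \bigm| f \in \map(K,X) \bigr\}.
  \]
  This is a functorial semi-norm. We call $c$ \emph{tame} if
  $|\cdot|_c$ is finite.
\end{defi}

By Thom's theorem, $c$ is tame as soon as $|[N]|_c<\infty$ for all
$d$-manifolds~$N$. Hence a manifold is strongly inflexible if and only
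if its cohomological fundamental class is tame. Moreover, $|\alpha|_c
\geq |\langle c,\alpha\rangle|$ for all $\alpha \in H_d(X;\R)$.

\begin{lem}\label{lem:tame}
  Bounded classes are tame, and so are pull-backs and cup products of
  tame classes. If $c \in H^d(X;\R)$ is tame and integral and $N$ is a
  manifold of any dimension, then $\{f^*c \mid f \in \map(N,X)\}$ is
  finite.
\end{lem}
\begin{proof}
  For bounded~$c$ we have $|\beta|_c \leq \|c\|_\infty \cdot
  \|\beta\|_1$, and the claim on pull-backs is clear. If $c$ is tame,
  then $\{f^*c \mid f \in \map(N,X)\}$ is a bounded subset of the
  finite-dimensional space~$H^d(N;\R)$. This gives the claim on cup
  products. For integral~$c$, this set also lies in a lattice.
\end{proof}

Our source of unbounded tame classes is the following standard fact.

\begin{lem}\label{lem:alg}
  Let $Z \subset \R^n$ be a real algebraic set. A function on~$Z$ that
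  is constant along every smooth path in~$Z$ takes only finitely many
  values.
\end{lem}
\begin{proof}
  The set~$Z$ is a finite union of connected smooth submanifolds
  of~$\R^n$ \cite[Proposition~2.9.10]{BCR}.
\end{proof}

\section{Strongly inflexible manifolds}\label{sec:sinflex}

We first prove a criterion for strong inflexibility and then apply it
to simply connected manifolds (Section~\ref{subsec:sc}) and to circle
bundles (Section~\ref{subsec:four}).

\subsection{Terminology}

We write $\Omega(M)$ for the de Rham algebra of~$M$ and refer to the
book of F\'elix, Halperin, and Thomas~\cite{FHT} for rational homotopy
theory. A \emph{finite Sullivan algebra} is a real differential graded
algebra $A = \Lambda(v_1,\dots,v_r)$ that is free graded commutative on
generators of positive degree with $dv_j \in
\Lambda(v_1,\dots,v_{j-1})$. Morphisms commute with the differentials.
If $\varphi \colon A \to B$ is a morphism, a \emph{closed
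$\varphi$-derivation} is a linear map $\theta \colon A \to B$ of
degree~$0$ with
\[ \theta(ab) = \theta(a)\varphi(b) + \varphi(a)\theta(b)
   \quad\text{and}\quad \theta d = d\theta .
\]
For $\varphi=\id_A$ we speak of closed derivations of~$A$.

Suppose that $v_1,\dots,v_s$ are closed, where $s=0$ is allowed. Let
$E$ be the free $A$-module on symbols $\delta v_{s+1},\dots,\delta v_r$
with $|\delta v_j|=|v_j|$. Let $\delta\colon A \to E$ be the derivation
with $v_j\mapsto 0$ for $j\leq s$ and $v_j \mapsto \delta v_j$
for~$j>s$. Setting $d(\delta v_j) := \delta(dv_j)$ makes $E$ a
differential module and $\delta$ a chain map. Closed
$\varphi$-derivations that vanish on $v_1,\dots,v_s$ are precisely the
maps $\bar\theta\circ\delta$, where $\bar\theta$ is a cocycle of
degree~$0$ in~$\Hom_A(E,B)$. The order of the generators gives a finite
filtration of~$E$ whose subquotients are shifted copies of~$A$.

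\begin{lem}[lifting derivations]\label{lem:lift}
  Suppose that the generators of~$A$ have degree at most~$k$ and that
  $\varphi\colon A \to B$ is bijective on~$H^i$ for $i\leq k$ and
  injective on~$H^{k+1}$. Then every closed $\varphi$-derivation
  induces the same map in cohomology as $\varphi\circ\theta$ for some
  closed derivation~$\theta$ of~$A$.
\end{lem}
\begin{proof}
  Take $s=0$. The cone~$C$ of~$\varphi$ has $H^i(C)=0$ for~$i\leq k$.
  The filtration of~$E$ gives $H^0(\Hom_A(E,C))=0$. Hence
  $H^0(\Hom_A(E,A))$ surjects onto $H^0(\Hom_A(E,B))$.
\end{proof}

\subsection{A criterion for strong inflexibility}

The criterion says that a critical point of the function $\varphi
\mapsto \int_M \varphi(\nu)$ with non-zero critical value forces $M$ to
be strongly inflexible. The reason is that critical points pull back
to critical points along all maps~$N \to M$, while on a fixed~$N$ there
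are only finitely many critical values. The model for this argument is
the rigidity of volumes of representations, as used by Brooks and
Goldman~\cite{BG} and by Derbez, Liu, Sun, and Wang~\cite{DLSW}. The
role of~$\delta\nu$ is familiar from the theory of variations of
characteristic classes~\cite{Fuks}, and the algebra~$\widehat A$ below
is the usual Koszul model of a critical locus.

\begin{thm}[critical point criterion]\label{thm:criterion}
  Let $M$ be a $d$-manifold, let $A=\Lambda(v_1,\dots,v_r)$ be a finite
  Sullivan algebra with generators of degree at most~$d-2$, let
  $\varphi\colon A \to \Omega(M)$ be a morphism, and let $\nu\in A^d$
  be a cocycle. Let $s \in \{0,\dots,r\}$ and suppose that:
  \begin{enumerate}
  \item For $j\leq s$, the generator~$v_j$ is closed and $\varphi(v_j)$
    represents a tame integral class.
  \item We have $\int_M \varphi(\nu) \neq 0$.
  \item We have $\int_M\theta(\nu)=0$ for all closed
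    $\varphi$-derivations~$\theta$ that vanish on $v_1,\dots,v_s$.
  \end{enumerate}
  Then $M$ is strongly inflexible.
\end{thm}

\begin{proof}
  \emph{Step~1: Lagrange multipliers.} Evaluation and integration
  define a pairing
  \[ H^0\bigl(\Hom_A(E,\Omega(M))\bigr) \times H^d\bigl(\Omega(M)\otimes_A E\bigr)
     \longrightarrow \R .
  \]
  The analogous pairings for the subquotients of~$E$ are perfect by
  Poincar\'e duality. By the five lemma, so is this one. Hence (3)
  says that $1\otimes\delta\nu$ is exact: there are forms~$\eta_j$ of
  degree $d-1-|v_j|$ with
  \begin{equation}\label{eq:eta}
    d\Bigl(\sum_{j>s} \eta_j\otimes\delta v_j\Bigr) = 1\otimes\delta\nu
    \quad\text{in } \Omega(M)\otimes_A E .
  \end{equation}
  Let $\widehat A := A\otimes\Lambda(p_r,\dots,p_{s+1})$ with $|p_j| =
  d-1-|v_j|$. We define $dp_j$ by comparing the coefficients of~$\delta
  v_j$ in the equation
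  \begin{equation}\label{eq:p}
    d\Bigl(\sum_{j>s} p_j\otimes\delta v_j\Bigr) = 1\otimes\delta\nu
    \quad\text{in } \widehat A\otimes_A E .
  \end{equation}
  Applying $d$ once more gives $\sum_j d^2p_j\otimes\delta v_j =
  1\otimes\delta d\nu=0$, so $d^2=0$. Moreover, $dp_j$ involves only~$A$
  and the $p_k$ with~$k>j$. Thus $\widehat A$ is a finite Sullivan
  algebra. By~\eqref{eq:eta}, the assignment $p_j\mapsto\eta_j$ extends
  $\varphi$ to a morphism $\widehat\varphi\colon\widehat A\to\Omega(M)$.

  \emph{Step~2: Rigidity.} Let $N$ be a $d$-manifold and let
  $\psi_t\colon\widehat A\to\Omega(N)$ be a smooth family of morphisms
  such that $\psi_t(v_j)$ is independent of~$t$ for~$j\leq s$. Then
  $\theta_t := \partial_t\psi_t|_A$ is a closed derivation
  along~$\psi_t|_A$ that vanishes on $v_1,\dots,v_s$. So $x\otimes\delta
  a\mapsto\psi_t(x)\,\theta_t(a)$ is a chain map $\widehat A\otimes_A
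  E\to\Omega(N)$. Applying it to~\eqref{eq:p} gives
  \[ \partial_t\psi_t(\nu) = d\Bigl(\sum_{j>s}\psi_t(p_j)\,\theta_t(v_j)\Bigr).
  \]
  Therefore $\int_N\psi_t(\nu)$ is constant.

  \emph{Step~3: Reduction to finite dimensions.} Choose a graded
  splitting $\Omega(N) = H\oplus d\Omega(N)\oplus C$ such that $H\oplus
  d\Omega(N)$ is the space of closed forms. Then $H$ is
  finite-dimensional. Let $\kappa\colon\Omega(N)\to C$ be inverse to~$d$
  on~$d\Omega(N)$ and zero on~$H\oplus C$. We call a morphism $\widehat
  A\to\Omega(N)$ \emph{normal} if it sends each generator into~$H\oplus C$.

  Every morphism~$\psi$ is homotopic to a normal one. To see this, let
  $I$ be the operator of integration from $0$ to~$t$ on
  $\Omega(N)\otimes\Lambda(t,dt)$, so that $dI+Id=\id-\ev_0$ and $\ev_0
  I=0$. Going through the generators~$w$ of~$\widehat A$ in order, set
  \[ \Psi(w) := \psi(w) + I\bigl(\Psi(dw)\bigr) - d(t\zeta_w),
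  \]
  where $\zeta_w\in\Omega(N)$ is chosen so that $\ev_1\Psi(w)\in H\oplus
  C$. Then $\Psi$ is a morphism, $\ev_0\Psi=\psi$, and $\ev_1\Psi$ is
  normal. The morphisms $\psi$ and $\ev_1\Psi$ agree in cohomology.

  A normal morphism satisfies $\psi(w) = h_w+\kappa(\psi(dw))$ with
  $h_w\in H^{|w|}$. Conversely, for each tuple $h=(h_w)_w$ this formula
  recursively defines a homomorphism~$\psi_h$ of graded algebras. For
  each $a\in\widehat A$, the form $\psi_h(a)$ depends polynomially
  on~$h$ and stays in a finite-dimensional space. Now fix classes
  $\xi_1,\dots,\xi_s$ in~$H^*(N;\R)$. The tuples~$h$ for which $\psi_h$
  commutes with~$d$ and $[h_{v_j}]=\xi_j$ for all $j\leq s$ form a real
  algebraic set. By Step~2 and Lemma~\ref{lem:alg}, $\int_N\psi_h(\nu)$
  takes finitely many values on this set. Hence $\int_N\psi(\nu)$ takes
  finitely many values on all morphisms~$\psi$ with
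  $[\psi(v_j)]=\xi_j$ for~$j \leq s$.

  Finally, consider $\psi=f^*\circ\widehat\varphi$ for smooth maps
  $f\colon N\to M$. By~(1) and Lemma~\ref{lem:tame}, only finitely many
  tuples $(\xi_1,\dots,\xi_s)$ occur. So $\deg f\cdot\int_M\varphi(\nu)
  = \int_N\psi(\nu)$ takes finitely many values, and (2) finishes the
  proof.
\end{proof}

\subsection{Simply connected manifolds}\label{subsec:sc}

One Sullivan algebra will serve for all dimensions~$d\geq 8$. With
indices in~$\Z/5$, let $A := \Lambda(x_i,y_i,z_i \mid i\in\Z/5)$, where
\[ |x_i|=2,\quad |y_i|=|z_i|=3,\qquad dx_i=dz_i=0,\quad dy_i=x_ix_{i+1}.
\]
The element $\omega := \sum_i x_i\,y_{i+1}\,y_{i+3}$ is a cocycle,
because a shift of the index matches the two sums in
\[ d\omega = \sum_i x_ix_{i+1}x_{i+2}\,y_{i+3} - \sum_i x_{i+3}x_{i+4}x_i\,y_{i+1}.
\]
Cocycles of this kind underlie the pentagonal Massey tensor of Nagy and
Nordstr\"om~\cite{NN}.

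\begin{lem}\label{lem:pentagon}
  For each $d\geq 8$ there is a linear form~$\alpha$ on~$H^d(A)$,
  defined over~$\Q$, such that $\alpha\circ H^d(\theta)\neq\alpha$ for
  all closed derivations~$\theta$ of~$A$.
\end{lem}
\begin{proof}
  Let $\theta$ be a closed derivation and write $\theta(x_i)=\sum_j
  a_{ij}x_j$. The element $\theta(x_ix_{i+1})=d\theta(y_i)$ is a linear
  combination of the~$x_kx_{k+1}$, and for $j\neq i$ its coefficient
  at~$x_jx_{i+1}$ is~$a_{ij}$. So $a_{ij}=0$ unless $j\in\{i,i+2\}$.
  The same argument with $x_{i-1}x_i$ shows that $a_{ij}=0$ unless
  $j\in\{i,i-2\}$. Let $Z$ be the span of the~$z_i$, i.e., the space of
  cocycles of degree~$3$. We obtain numbers~$a_i$ with
  \[ \theta(x_i)=a_ix_i,\qquad \theta(y_i)\in(a_i+a_{i+1})\,y_i+Z,\qquad \theta(Z)\subset Z.
  \]

  All coboundaries lie in the ideal generated by the~$x_ix_{i+1}$. So
  taking the coefficient of a monomial outside this ideal is a linear
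  form on cohomology. We define $\alpha$ as a sum of such forms, assume
  that $\alpha\circ H^d(\theta)=\alpha$, and derive a contradiction.

  \emph{Let $d=2m$ with~$m\geq 4$.} We let $\alpha$ be the sum of the
  coefficients of the monomials $x_i^m$ for $i\in\Z/5$ and
  $x_1^{m-3}y_2y_4$. Evaluating on~$x_i^m$ gives $a_i=1/m$ for all~$i$.
  We have $\alpha(x_1^{m-4}\omega)=1$, and up to terms that involve
  the~$z_i$, the derivation~$\theta$ multiplies $x_1^{m-4}\omega$ by
  $(m+1)/m$. This gives the contradiction $(m+1)/m=1$.

  \emph{Let $d=2m+1$ with~$m\geq 4$.} We let $\alpha$ be the sum of the
  coefficients of the fifteen monomials
  \[ x_i^{m-1}z_i,\qquad x_i^{m-4}z_iz_{i+1}z_{i+2},\qquad x_i^{m-2}x_{i+2}\,y_{i+1}
     \qquad (i\in\Z/5).
  \]
  Evaluating on all $x_j^{m-1}z_i$ shows that $\theta(z_i)=b_iz_i$, where
  \[ (m-1)\,a_i+b_i=1 . \]
  Evaluating on $x_i^{m-4}z_iz_{i+1}z_{i+2}$ then gives
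  \[ (m-4)\,a_i+b_i+b_{i+1}+b_{i+2}=1 . \]
  Next, $\alpha$ takes the value~$1$ on the cocycle
  $x_i^{m-3}x_{i+2}\,(x_iy_{i+1}-x_{i+2}y_i)$. Its image under~$\theta$
  is a multiple of itself plus terms in $x_i^{m-2}x_{i+2}Z +
  x_i^{m-3}x_{i+2}^2Z$, on which $\alpha$ vanishes. Therefore
  \[ (m-2)\,a_i+a_{i+1}+2a_{i+2}=1 . \]
  With $a:=\sum_i a_i$ and $b:=\sum_i b_i$, summation over~$i$ yields
  \[ (m-1)a+b=5,\qquad (m-4)a+3b=5,\qquad (m+1)a=5 . \]
  The first and third equations give $b=2a$. The second one then reads
  $(m+2)a=5$, which contradicts the third.
\end{proof}

\begin{prop}[dimension at least~$8$]\label{prop:eight}
  For each $d\geq 8$ there is a strongly inflexible simply connected
  $d$-manifold.
\end{prop}
\begin{proof}
  Let $X$ be the product of $K(\Z^5,3)$ with the homotopy fibre of the
  map $K(\Z^5,2)\to K(\Z^5,4)$ given by the classes~$x_ix_{i+1}$. Then
  $X$ is simply connected and of finite type, with real Sullivan
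  model~$A$. We view the form~$\alpha$ of Lemma~\ref{lem:pentagon} as a
  class in~$H_d(X;\Q)$; it is non-zero, as $\theta=0$ shows.

  By Thom's theorem, a non-zero multiple of~$\alpha$ is represented by
  a map $g\colon M\to X$ from a $d$-manifold. By surgery below the
  middle dimension~\cite[Proposition~4]{Kreck}, we may assume that $g$
  and the stable normal bundle define a $\lfloor d/2\rfloor$-connected
  map $M\to X\times B\mathrm{SO}$. Then $M$ is simply connected. Since
  $d\geq 8$, the map~$g^*$ on real cohomology is bijective in degrees at
  most~$3$ and injective in degree~$4$. Let $\varphi\colon
  A\to\Omega(M)$ be a morphism that induces~$g^*$. On cocycles of
  degree~$d$, the form $\int_M\varphi(\args)$ is a non-zero multiple
  of~$\alpha$.

  The forms $\alpha\circ H^d(\theta)$, for closed derivations~$\theta$
  of~$A$, make up a subspace of the dual of the finite-dimensional
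  space~$H^d(A)$, and this subspace does not contain~$\alpha$. So there
  is a cocycle~$\nu\in A^d$ with $\alpha(\nu)\neq0$ and
  $\alpha(\theta(\nu))=0$ for all~$\theta$. By Lemma~\ref{lem:lift} with
  $k=3$, the hypotheses of Theorem~\ref{thm:criterion} hold with~$s=0$.
\end{proof}

The bound~$8$ cannot be lowered:

\begin{prop}[dimension~$7$]\label{prop:seven}
  Every simply connected $7$-manifold~$M$ has a self-map of degree
  different from $0$ and~$\pm1$.
\end{prop}
\begin{proof}
  By a theorem of Manin~\cite[Theorem~A and Section~4]{Manin}, a simply
  connected manifold has such a self-map if its Sullivan minimal model
  has \emph{positive weights}, i.e., a second grading that is positive
  on generators and preserved by the differential. A grading of this
  kind on the Quillen model induces one on its cochain algebra and
  hence on the Sullivan minimal model.

  Let $(\mathbb L(W),\partial)$ be the minimal Quillen model of~$M$,
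  where $W_k\cong H_{k+1}(M;\Q)$ for~$k \geq 1$. Then $W = W_1\oplus
  W_2\oplus W_3\oplus W_4\oplus\Q\mu$ with~$|\mu|=6$. Put $L:=\mathbb
  L(W_1\oplus W_2)$. For degree reasons, $\partial$ vanishes on~$L$ and
  maps $W_3\oplus W_4$ to~$L$. The quadratic part of~$\partial$ is dual
  to the cup product. So, by Poincar\'e duality, there are bases
  $(e_i)$, $(g_j)$, $(h_j)$, $(f_i)$ of $W_1$, $W_2$, $W_3$, $W_4$ with
  \[ \partial\mu=\sum_i[e_i,f_i]+\sum_j[g_j,h_j]+q+r,
     \qquad q\in[W_1,[W_1,W_3]],\quad r\in L_5 .
  \]
  Write $r=\sum_i[e_i,u_i]+\sum_j[g_j,v_j]$ with $u_i\in L_4$ and
  $v_j\in L_3$. Taking $h_j+v_j$ as a generator in place of~$h_j$
  absorbs the second sum. Rewriting $q$ in the new generators produces
  only additional terms in~$[W_1,L_4]$. All terms in~$[W_1,L_4]$ can
  then be absorbed by adding elements of~$L_4$ to the~$f_i$. These
  substitutions do not change $\partial h_j$ or~$\partial f_i$. Thus we
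  may assume that~$r=0$.

  Now give $W_1,W_2,W_3,W_4,\mu$ the weights $1,2,2,3,4$. On~$L$ the
  weight equals the degree, so $\partial$ preserves the weight
  on~$W_3\oplus W_4$. Each term of~$\partial\mu$ has weight~$4$. So
  $\partial$ preserves weights.
\end{proof}

\begin{rem}[a conflict with the literature]\label{rem:cmv}
  One of the algebras of Arkowitz and Lupton~\cite[Section~5]{AL} is
  $\Lambda(x,y,u_1,u_2,u_3,z)$, with degrees $8$, $10$, $33$, $35$,
  $37$, $119$ and
  \[ du_1=x^3y,\quad du_2=x^2y^2,\quad du_3=xy^3,\quad dz=P_0+P_1 .
  \]
  Here $P_0=x^{15}+y^{12}$ and $P_1=x^4q_1q_2$, with $q_1=xu_2-yu_1$ and
  $q_2=xu_3-yu_2$. It is the minimal model of a $208$-manifold with
  fundamental cocycle~$x^{26}$. A closed derivation~$\theta$ multiplies
  $x$ and~$y$ by scalars $a$ and~$b$. Reducing $\theta(dz)=d\theta(z)$
  modulo~$xy$ gives $15a=12b=9a+5b$, so $a=b=0$. By
  Lemma~\ref{lem:lift} and Theorem~\ref{thm:criterion}, this manifold is
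  strongly inflexible, whereas Costoya, Mu\~noz, and Viruel assert the
  opposite~\cite[Theorem~B]{CMV}.

  Write a dot for~$\delta$ on $\Lambda(x,y,u_1,u_2,u_3)$. Hypothesis~(3)
  of their criterion~\cite[Section~4]{CMV} requires that $x^{11}\dot
  P_1$ does not lie in the ideal $(P_0,\dot P_0,P_1)$ modulo
  coboundaries. However, for the cocycle
  \[ \gamma := (x\dot u_2-2\dot xu_2-2\dot yu_1)\,q_2+q_1\,(x\dot u_3-\dot xu_3-3\dot yu_2),
  \]
  expanding the differentials of $u_1\dot u_1$, $u_1\dot u_2$, $u_3\dot
  u_2$, and $u_3\dot u_3$ shows that, modulo coboundaries,
  \[ x^{15}\gamma\equiv x^{15}\delta(q_1q_2)-5x^{14}\dot x\,q_1q_2
     \quad\text{and}\quad y^{12}\gamma\equiv 5y^{11}\dot y\,q_1q_2 .
  \]
  Hence $x^{11}\dot P_1\equiv\gamma P_0-\frac5{12}\,q_1q_2\dot
  P_0+\frac{61}4\,x^{10}\dot xP_1$, and that hypothesis fails for this
  algebra. None of our proofs depends on this remark.
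\end{rem}

\subsection{An aspherical example in dimension four}\label{subsec:four}

Our example is a circle bundle over a hyperbolic $3$-manifold. For
circle bundles with non-torsion Euler class over hyperbolic manifolds,
Neofytidis, Sun, Tian, Wang, and Wang proved that the set of degrees is
finite whenever the domain is a circle bundle as well~\cite{NSTWW}. We
need to treat arbitrary domains.

\begin{proof}[Proof of Theorem~\ref{thm:aspherical}]
  In dimensions at most~$2$, the manifolds with vanishing simplicial
  volume are spheres and tori, and these are not inflexible. The cases
  $d=3$ and $d\geq5$ are due to Fauser and L\"oh~\cite[Theorem~1.3]{FL}.
  So let~$d=4$.

  Every $3$-manifold has a hyperbolic two-fold branched
  covering~\cite{Brooks}. Hence there is a hyperbolic $3$-manifold~$B$
  with a map of non-zero degree to $S^1\times\Sigma_2$, where $\Sigma_2$
  is the surface of genus~$2$. Pulling back a generator of~$H^1(S^1;\Z)$
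  and a symplectic basis of~$H^1(\Sigma_2;\Z)$, we obtain closed
  $1$-forms $t,x,y,x',y'$ on~$B$ with integral periods such that
  \[ [xy]=[x'y'],\qquad [xx']=[xy']=0,\qquad D:=\int_B txy\neq0 .
  \]
  Let $\pi\colon M\to B$ be a principal circle bundle with a connection
  form~$u$ satisfying $du=\pi^*(tx)$. Then $M$ is aspherical
  and~$\|M\|=0$. Since $[tx]\neq0$, the Gysin sequence shows that
  $\pi^*$ is bijective on~$H^1(\args;\R)$ and has kernel $\R[tx]$
  on~$H^2(\args;\R)$. From now on we omit $\pi^*$ from the notation.

  Let $A$ be the finite Sullivan algebra with the following generators.
  There are closed generators $t,x,y,x',y'$ of degree~$1$ and a
  generator~$u$ with~$du=tx$. For each of the ten pairs $a,b$ among the
  first five, there are a closed generator~$e_{ab}$ of degree~$2$ and a
  generator~$w_{ab}$ with $dw_{ab}=ab-e_{ab}$. Let $\varphi\colon
  A\to\Omega(M)$ send $t,x,y,x',y',u$ to the forms of the same name,
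  $e_{ab}$ to~$ab$, and $w_{ab}$ to~$0$. We take the~$e_{ab}$ as
  $v_1,\dots,v_s$. Their images represent integral classes that are
  pulled back from the hyperbolic manifold~$B$, so they are tame. The
  cocycle $\nu:=utxy$ satisfies $\int_M\varphi(\nu)=\pm D\neq0$.

  It remains to check hypothesis~(3) of Theorem~\ref{thm:criterion}.
  Let $\theta$ be a closed $\varphi$-derivation that vanishes on
  the~$e_{ab}$. After adding a coboundary in $\Hom_A(E,\Omega(M))$, we
  may assume that $\dot a:=\theta(a)$ is a closed $1$-form on~$B$ for
  each $a\in\{t,x,y,x',y'\}$. The form $\dot ab+a\dot b=d\theta(w_{ab})$
  is exact on~$M$, so its class on~$B$ is a multiple of~$[tx]$. Therefore
  \[ \int_B(\dot ab+a\dot b)\,c=0\qquad\text{for all } c\in\{t,x,x',y'\}.
  \]
  We abbreviate $\tau:=\int_B\dot txy=\int_B\dot tx'y'$ and
  \[ \xi:=\int_Bt\dot xy,\quad \eta:=\int_Btx\dot y,\quad
     \xi':=\int_Bt\dot x'y',\quad \eta':=\int_Btx'\dot y' .
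  \]
  The triples $(a,b,c)=(t,x',y')$, $(t,y',x')$, $(x',y',t)$ give
  $\tau+\xi'=\tau+\eta'=\xi'+\eta'=0$, so~$\tau=0$. The triples
  $(t,y,x)$ and $(x,y,t)$ give $\tau+\eta=\xi+\eta=0$, so~$\xi=\eta=0$.

  Write $\dot tx+t\dot x=\lambda\,tx+d\beta$ on~$B$. Multiplying by~$y$
  and integrating gives $\lambda D=\tau+\xi=0$. Thus $\theta(u)-\beta$
  is closed, and so $\theta(u)$ is a form on~$B$ plus an exact form. It
  follows that $\int_M\theta(u)\,txy=0$, and hence
  \[ \int_M\theta(\nu)=\int_Mu\,\theta(txy)=\pm(\tau+\xi+\eta)=0 .
  \]
  By Theorem~\ref{thm:criterion}, $M$ is strongly inflexible.
\end{proof}

\section{Exotic finite functorial semi-norms}\label{sec:exotic}

We first deduce Theorem~\ref{thm:sc}. We then construct a family of
tame classes in degree~$2$ (Section~\ref{subsec:two}) and use it to
prove Theorem~\ref{thm:universal} (Section~\ref{subsec:universal}).

\subsection{Semi-norms on simply connected spaces}

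\begin{proof}[Proof of Theorem~\ref{thm:sc}]
  Proposition~\ref{prop:eight} shows that (1) implies~(2). If $M$ is as
  in~(2), then its cohomological fundamental class~$c$ is tame and
  $|[M]|_c\geq1$, which gives~(3).

  It remains to show that (3) fails for~$d\leq7$. For $d\leq6$ this is
  due to Crowley and L\"oh~\cite[Theorem~1.3]{CL}. By
  Proposition~\ref{prop:seven}, a finite functorial semi-norm vanishes
  on the fundamental class of every simply connected $7$-manifold.
  Push-forwards of such classes span~$H_7(X;\R)$ for every simply
  connected space~$X$.
\end{proof}

\subsection{Tame classes in degree two}\label{subsec:two}

We need a class whose multiples have very small genus, although no
single surface represents infinitely many of them. A related phenomenon
for commutator length was found by Muranov~\cite{Muranov}, by a
different method.

Let $\Gamma<\mathrm{PSL}_2(\R)$ be the $(2,3,7)$-triangle group; it is
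perfect. We fix a hyperbolic surface~$S$ whose fundamental group has
finite index in~$\Gamma$. Let $e$ be the normalised Euler cocycle of
the action of~$\Gamma$ on the circle, which has values in~$\{0,1\}$. We
orient~$S$ so that the non-zero integer $e_0:=\langle e,[S]\rangle$ is
positive. For each $n\geq1$ we fix a connected $n$-sheeted
covering~$S_n$ of~$S$, and we write $v_n\in H^2(S_n;\Z)$ for the
positive generator.

\begin{prop}\label{prop:two}
  For every sequence $(k_n)_{n\geq1}$ of positive integers there are a
  connected CW-complex~$X$ containing~$S$, a class $c\in H^2(X;\Z)$, and
  maps $s_n\colon S_n\to X$ such that $c$ is tame, $\langle
  c,[S]\rangle=e_0$, and
  \[ (s_n)_*[S_n]=nk_n\cdot[S]\quad\text{in } H_2(X;\Q)\text{ for all } n\geq1 .
  \]
\end{prop}

The point is that the surfaces~$S_n$ do not depend on the
sequence~$(k_n)$. We will realise the $n$-th relation in a space~$W_n$
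and join $W_n$ to~$S$ by a chain that surfaces of small genus cannot
cross.

\begin{proof}
  \emph{Step~1: The spaces~$W_n$.} Let $G_k:=\Gamma^k\rtimes\Sym(k)$, so
  that $\Gamma=G_1\subset G_2\subset\cdots$, and let $G:=\bigcup_kG_k$.
  The formula
  \[ c_G\bigl((\gamma,\sigma),(\gamma',\sigma')\bigr):=\sum_i e(\gamma_i,\gamma'_{\sigma^{-1}(i)})
  \]
  defines an integral cocycle on~$G$ that extends~$e$ and is bounded
  by~$k$ on~$G_k$. We use classifying spaces with $BG_k\subset BG$.
  Because $\Gamma$ is perfect, $H_1(G_k;\Q)=0$. Moreover, the K\"unneth
  theorem and the conjugacy of the $k$ factors show that the diagonal
  $\Gamma\to G_k$ induces on~$H_2(\args;\Q)$ the $k$-fold multiple of
  the map induced by the inclusion of~$G_1$.

  Let $E_n\to S$ be a connected $nk_n$-sheeted covering, and let
  $j_n\colon E_n\to B\Gamma\subset BG_{k_n}$ be the resulting map. As
  the genus of~$E_n$ is at least that of~$S_n$, there is a map
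  $q_n\colon E_n\to S_n$ of degree~$1$. Let $\Delta_n\colon S_n\to
  B\Gamma\to BG_{k_n}$ be induced by the diagonal. In
  $H_2(BG_{k_n}\times S_n;\Q)$, the maps $(j_n,q_n)$ and
  $(\Delta_n,\id)$ both represent the class $nk_n[S]+[S_n]$.

  Let $W_n\to BG_{k_n}\times S_n$ be the principal circle bundle with
  Euler class $c_G-nk_ne_0\,v_n$. This class vanishes on both surfaces,
  so the two maps lift to
  \[ \hat\jmath_n\colon E_n\longrightarrow W_n\qquad\text{and}\qquad s_n\colon S_n\longrightarrow W_n .
  \]
  The cap product with the Euler class sends $[S]\times\gamma$
  to~$e_0\gamma$ for $\gamma\in H_1(S_n;\Q)$, so it maps onto
  $H_1(BG_{k_n}\times S_n;\Q)$. By the Gysin sequence, $H_2(W_n;\Q)$
  injects into the homology of the base. Hence
  $(\hat\jmath_n)_*[E_n]=(s_n)_*[S_n]$ in~$H_2(W_n;\Q)$. The
  map~$\hat\jmath_n$ is $\pi_1$-injective because $j_n$ is.

  \emph{Step~2: The space~$X$.} Every group embeds into an acyclic
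  group~\cite{BDH}. So there are an acyclic CW-complex~$Q$ and
  $\pi_1$-injective maps $i_n\colon E_n\to Q$. For each~$n$ take $n$
  copies $P_{n,1},\dots,P_{n,n}$ of~$E_n\times Q$, and join consecutive
  members of the list
  \[ S,\ P_{n,1},\ \dots,\ P_{n,n},\ W_n \]
  by cylinders $E_n\times[0,1]$. The cylinders are attached to~$S$ by
  the covering map and to~$W_n$ by~$\hat\jmath_n$. They are attached to
  each~$P_{n,l}$ by $x\mapsto(x,i_n(x))$ from the left and by
  $x\mapsto(x,*)$ from the right. Let $X$ be the union of these branches
  along their common copy of~$S$; we may take all attaching maps to be
  cellular. All of them are $\pi_1$-injective.

  Because $Q$ is acyclic, the two attaching maps into~$P_{n,l}$ agree in
  homology. Together with Step~1 this gives $(s_n)_*[S_n]=nk_n[S]$.

  Define $r\colon X\to BG$ as the map $S\to B\Gamma$ on~$S$, as the
  projection to~$BG_{k_n}$ on~$W_n$, and as the projection to~$E_n$
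  followed by~$j_n$ on the rest of the $n$-th branch. Let $c:=r^*c_G$.
  Then $\langle c,[S]\rangle=e_0$.

  We call the middle sections $E_n\times\{1/2\}$ of the cylinders
  \emph{walls}. Let $X_n$ be the part of the $n$-th branch beyond its
  first wall. Projecting to~$E_n$ and applying~$\hat\jmath_n$ retracts
  $X_n$ onto~$W_n$, compatibly with~$r$. On~$W_n$ the Euler class
  vanishes. Hence $c|_{X_n}$ is the pull-back of $nk_ne_0\,v_n$ along a
  map~$X_n\to S_n$.

  \emph{Step~3: Tameness.} Let $f\colon\Sigma\to X$ be a map from a
  surface, let $m:=\chi^-(\Sigma)$, and let $K:=\max(1,k_1,\dots,k_m)$.
  We show that
  \begin{equation}\label{eq:bound}
    |\langle f^*c,[\Sigma]\rangle|\leq 2Km .
  \end{equation}
  After a homotopy, $f$ is transverse to the walls, whose preimage is
  then a finite union of circles. If one of these circles is
  null-homotopic in its wall, we cut $\Sigma$ along it and cap off both
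  sides by parallel discs next to the wall. This preserves the homology
  class, lowers the number of circles, and does not increase the sum
  of~$\chi^-$ over the components. So we may assume that all circles are
  essential in their walls. It suffices to prove $|\langle
  f^*c,[\Sigma']\rangle|\leq2K\chi^-(\Sigma')$ for each
  component~$\Sigma'$ of the resulting surface; note that
  $\chi^-(\Sigma')\leq m$.

  Cut $\Sigma'$ along the circles. No piece is a disc, because the
  attaching maps are $\pi_1$-injective. Thus all pieces with boundary
  have $\chi\leq0$. A piece that joins the two walls next to~$P_{n,l}$
  is not an annulus: if $(\gamma,i_{n*}\gamma)$ is conjugate to
  $(\gamma',1)$ in $\pi_1(E_n)\times\pi_1(Q)$, then $\gamma=1$. So such
  a piece has~$\chi\leq-1$. If $f(\Sigma')$ meets both the first and the
  last wall of the $n$-th branch, then by connectedness there is such a
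  piece for each $l\in\{1,\dots,n\}$, and therefore~$n\leq m$.

  Suppose that $f(\Sigma')$ meets $W_n$ for some~$n>m$. By the previous
  paragraph, it lies in~$X_n$. Since $\chi^-(S_n)\geq
  n>\chi^-(\Sigma')$, every map $\Sigma'\to S_n$ has degree~$0$. So
  $\langle f^*c,[\Sigma']\rangle=0$.

  Otherwise, $r\circ f$ maps $\Sigma'$ into~$BG_K$, where $c_G$ is
  bounded by~$K$. Hence $|\langle f^*c,[\Sigma']\rangle|\leq
  K\|\Sigma'\|=2K\chi^-(\Sigma')$. This proves~\eqref{eq:bound}, and so
  $c$ is tame.
\end{proof}

\subsection{Non-existence of universal semi-norms}\label{subsec:universal}

Degrees~$d\geq4$ can be reached from degree~$2$ by taking products with
hyperbolic manifolds. For degree~$3$ we need two lemmas. In the rest of
this section, indices~$i$ lie in~$\Z/3$ and $T$ denotes the $3$-torus.

\begin{lem}[triple products]\label{lem:triple}
  Let $a_1,a_2,a_3\in H^1(Y;\Z)$. If the three classes $a_{i+1}a_{i+2}$
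  are tame, then so is~$a_1a_2a_3$.
\end{lem}
\begin{proof}
  Let $N$ be a $3$-manifold. By Lemma~\ref{lem:tame}, the classes
  $f^*(a_{i+1}a_{i+2})$ take finitely many values as $f$ ranges over
  $\map(N,Y)$. So it suffices to show, for fixed $w_i\in H^2(N;\R)$,
  that $F(x):=\langle x_1x_2x_3,[N]\rangle$ takes finitely many values
  on the algebraic set
  \[ \bigl\{x\in H^1(N;\R)^3\bigm| x_{i+1}x_{i+2}=w_i\text{ for all } i\bigr\}.
  \]
  On this set, $F(x)=\langle x_iw_i,[N]\rangle$ for each~$i$. Along a
  smooth path in it, the Leibniz rule therefore gives $\dot
  F=\sum_i\langle\dot x_iw_i,[N]\rangle=3\dot F$. So $\dot F=0$, and
  Lemma~\ref{lem:alg} applies.
\end{proof}

\begin{lem}[torus bundles]\label{lem:torus}
  Let $p\colon Y\to R$ be a principal $T$-bundle over a connected
  CW-complex, with rational Euler classes
  $\varepsilon_1,\varepsilon_2,\varepsilon_3$, and consider $p_*\colon
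  H_3(Y;\Q)\to H_3(R;\Q)$.
  \begin{enumerate}
  \item If the $\varepsilon_i$ are linearly independent, then the image
    of~$p_*$ contains every class~$b$ with $\varepsilon_i\cap b=0$ for
    all~$i$.
  \item If the six products $\varepsilon_i\varepsilon_j$ are linearly
    independent, then every finite functorial semi-norm vanishes on the
    kernel of~$p_*$.
  \end{enumerate}
\end{lem}
\begin{proof}
  We use rational coefficients. In the Serre spectral sequence of $T\to
  Y\to R$, the differential~$d^2$ is given by the cap products with
  the~$\varepsilon_i$. Under the hypothesis of~(1), $d^2b=0$ and
  $d^2\colon H_2(R)\otimes H_1(T)\to H_2(T)$ is surjective. So
  $E^3_{0,2}=0$ and $b$ survives.

  For~(2), consider the Serre spectral sequence of $Y\to R\to BT$. The
  kernel of~$p_*$ is generated by the differentials coming from
  $E^2_{2,2}$ and~$E^4_{4,0}$. The second one is zero, because
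  $H_4(R)\to H_4(BT)$ is surjective. Up to sign, the first one is the
  map $H_1(T)\otimes H_2(Y)\to H_3(Y)$ induced by the action. So the
  kernel is spanned by push-forwards of classes $[S^1]\times z\in
  H_3(S^1\times Y)$. A self-map of $S^1\times Y$ doubles these classes,
  so every finite functorial semi-norm vanishes on them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
  Let $|\cdot|$ be a finite functorial semi-norm on~$H_d(\args;\R)$. It
  suffices to find a class~$\beta$ with $|\beta|=0$ and a tame
  class~$\zeta$ with $\langle\zeta,\beta\rangle\neq0$. Then
  $|\cdot|_\zeta$ is finite and not carried by~$|\cdot|$.

  \emph{Let $d=2$ or~$d\geq4$.} Let $H$ be a point if~$d=2$, and a
  hyperbolic $(d-2)$-manifold otherwise. Its cohomological fundamental
  class~$v$ is tame. Choose positive integers $k_n\geq|[S_n\times H]|$
  and let $X$ and~$c$ be as in Proposition~\ref{prop:two}. The class
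  $\beta:=[S]\times[H]\in H_d(X\times H;\R)$ satisfies
  \[ |\beta|\leq\frac{|[S_n\times H]|}{nk_n}\leq\frac1n\qquad\text{for all } n\geq 1,
  \]
  so~$|\beta|=0$. The class $\zeta:=c\times v$ is tame by
  Lemma~\ref{lem:tame}, and $\langle\zeta,\beta\rangle=e_0\neq0$.

  \emph{Let~$d=3$.} Let $a_1,a_2,a_3$ be the standard basis
  of~$H^1(T;\Z)$, with dual basis $\gamma_1,\gamma_2,\gamma_3$
  of~$H_1(T;\Z)$. On a product $T\times Z^3$, a subscript~$i$ on a class
  of~$Z$ indicates the $i$-th factor~$Z$. Let $Y_n$ be the principal
  $T$-bundle over $R_n:=T\times S_n^3$ with the Euler classes
  $\varepsilon_{n,i}:=a_{i+1}a_{i+2}-(v_n)_i$. These are linearly
  independent, and their cap products with
  \[ b_n:=[T]+\sum_i\gamma_i\times[S_n]_i\in H_3(R_n;\Q)
  \]
  vanish. By Lemma~\ref{lem:torus}~(1), $b_n$ lifts to a class
  $\beta_n\in H_3(Y_n;\Q)$.

  Now choose positive integers $m_n\geq|\beta_n|$ and apply
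  Proposition~\ref{prop:two} with $k_n:=ne_0m_n^2$. With $t_n:=ne_0m_n$
  we then have
  \[ (s_n)_*[S_n]=\frac{t_n^2}{e_0}\,[S]\qquad\text{and}\qquad s_n^*c=t_n^2\,v_n .
  \]
  Let $p\colon Y\to R:=T\times X^3$ be the principal $T$-bundle with the
  Euler classes $\varepsilon_i:=a_{i+1}a_{i+2}-c_i$. On~$Y$ we have
  $p^*(a_{i+1}a_{i+2})=p^*c_i$, so $\zeta:=p^*(a_1a_2a_3)$ is tame by
  Lemma~\ref{lem:triple}. The six products $\varepsilon_i\varepsilon_j$
  are linearly independent, as one sees on $T\times S\times S\times S$.
  There, $\varepsilon_i^2=-2a_{i+1}a_{i+2}c_i$, and for $i\neq j$ the
  term $c_ic_j$ occurs only in~$\varepsilon_i\varepsilon_j$.

  Let $f_n\colon R_n\to R$ be multiplication by~$t_n$ on~$T$ and $s_n$
  on each of the other factors. Then
  $f_n^*\varepsilon_i=t_n^2\varepsilon_{n,i}$. So $f_n$ is covered by a
  map $F_n\colon Y_n\to Y$ that is multiplication by~$t_n^2$ on the
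  fibres. Moreover,
  \[ (f_n)_*b_n=t_n^3\cdot\Bigl([T]+\frac1{e_0}\sum_i\gamma_i\times[S]_i\Bigr).
  \]
  Thus the classes $t_n^{-3}(F_n)_*\beta_n$ all have the same image
  under~$p_*$, and $\zeta$ takes the value~$1$ on them. Let $\beta$ be
  the first of these classes. By Lemma~\ref{lem:torus}~(2),
  \[ |\beta|=\bigl|t_n^{-3}(F_n)_*\beta_n\bigr|\leq\frac{|\beta_n|}{t_n^3}\leq\frac1n
     \qquad\text{for all } n\geq1 .
  \]
  Hence $|\beta|=0$ and $\langle\zeta,\beta\rangle=1$.
\end{proof}

By the theorem of L\"oh and Witzig, infinite complexes cannot be
avoided in the first statement of Theorem~\ref{thm:universal}. For the
$\ell^1$-semi-norm alone, Theorem~\ref{thm:aspherical} avoids them in
every degree except~$2$.

\begin{question}\label{q:finite}
  Is there a finite CW-complex with a class in degree~$2$ whose
  $\ell^1$-semi-norm is zero, but on which some finite functorial
  semi-norm is non-zero?
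\end{question}

\end{document}
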